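\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}

\title[Uniqueness for Lane--Emden problems of arbitrary order]{Uniqueness for Lane--Emden Equations and Systems of Arbitrary Order in a Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirichlet problem for $(-\Delta)^\alpha u=|u|^p$ in a ball has at most one nontrivial solution, for every real $\alpha>0$, every $p>1$ and every dimension. For integer $\alpha$ this solves an open problem of Cassani and Schiera, who reached $\alpha=4$. For $0<\alpha<1$ it removes the Morse index assumption from the known results on the fractional Lane--Emden equation. We also prove uniqueness for cyclic systems of any real orders $\alpha_j\ge1$, and show that such a system is solvable in the ball exactly when it has no bounded positive radial solution in the whole space.
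\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $B$ be the unit ball of $\R^N$ and let $p>1$. By a classical theorem of Gidas, Ni and Nirenberg \cite{GNN}, the problem
\begin{equation}\label{eq}
\begin{cases}
(-\Delta)^\alpha u=|u|^p & \text{in } B,\\
\dfrac{\partial^k u}{\partial\nu^k}=0,\quad 0\le k\le\alpha-1, & \text{on }\partial B
\end{cases}
\end{equation}
has at most one nontrivial solution when $\alpha=1$. The biharmonic case was settled in \cite{Da95,FGW}, and several Lane--Emden systems were treated in \cite{Da04,CWS,Sc}. Cassani and Schiera \cite{CS} proved uniqueness for \eqref{eq} when $\alpha\le 4$, and for cyclic systems of equations of these orders. Their proof follows the signs of the iterated Laplacians of the difference of two solutions. They left the case $\alpha\ge5$ as an open problem.

The question also makes sense for non-integer $\alpha$, with $u=0$ outside $B$. For $0<\alpha<1$, uniqueness is known among solutions of least energy or of Morse index one \cite{DP,DIS2,FW2}. Among all solutions it is known when $N=1$ \cite{FW1}, when $p$ or $\alpha$ is close to $1$ \cite{DIS1}, and, by recent work of De Marchis, Ianni and Salda\~na \cite{DMIS}, when $p$ is close to the critical exponent. The last authors conjecture uniqueness and nondegeneracy for all subcritical $p$ in a class of symmetric domains containing the ball. We know of no uniqueness result for \eqref{eq} with $p>1$ and non-integer $\alpha>1$.

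\subsection*{Main results}
One notion of solution covers all orders. Set $\delta(x)=1-|x|^2$ and $\theta=\theta(x,y)=\delta(x)\delta(y)$. For every $\alpha>0$ the Dirichlet Green function of $(-\Delta)^\alpha$ in $B$ is given by Boggio's formula \cite{GGS,DG,AJS}
\begin{equation}\label{boggio}
G_\alpha(x,y)=k_\alpha\int_0^{\theta}\frac{z^{\alpha-1}\,dz}{(z+|x-y|^2)^{N/2}},\qquad k_\alpha=\frac{\Gamma(N/2)}{4^\alpha\pi^{N/2}\Gamma(\alpha)^2}.
\end{equation}
Write $\G_\alpha f=\int_BG_\alpha(\cdot,y)f(y)\,dy$. A \emph{solution} of \eqref{eq} is a function $u\in C(\overline B)$ with $u=\G_\alpha(|u|^p)$, and similarly for systems. This includes the classical solutions when $\alpha$ is an integer, and the bounded weak solutions otherwise.

\begin{theorem}\label{thm1}
Let $N\ge1$, $p>1$, and let $\alpha>0$ be any real number. Then \eqref{eq} has at most one nontrivial solution. It has exactly one if and only if $(N-2\alpha)p<N+2\alpha$.
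\end{theorem}

\noindent The new assertion is the uniqueness. The range of existence is the familiar one, see \cite{PS,GGS,RS2}, and our arguments recover it along the way.

Next we consider, with indices taken modulo $m\geq1$, the system
\begin{equation}\label{sys}
(-\Delta)^{\alpha_j}u_j=|u_{j+1}|^{p_j}\quad\text{in }B,\qquad j=1,\dots,m,
\end{equation}
under Dirichlet conditions. Let $\G^\infty_\alpha$ be the integral operator on $\R^N$ whose kernel is \eqref{boggio} with $\theta$ replaced by $\infty$. This is the Riesz kernel of order $2\alpha$ if $N>2\alpha$, and is identically $+\infty$ otherwise. By an \emph{entire solution} we mean a bounded, continuous, positive and radial solution of
\begin{equation}\label{entire}
U_j=\G^\infty_{\alpha_j}(U_{j+1}^{p_j})\quad\text{in }\R^N,\qquad j=1,\dots,m.
\end{equation}

\begin{theorem}\label{thm2}
Let $N\ge1$, and let $\alpha_j\ge1$, $p_j>0$ be real numbers with $\prod_jp_j\ne1$. Then \eqref{sys} has at most one nontrivial solution. Moreover:
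\begin{enumerate}
\item[(i)] It has one if and only if \eqref{entire} has no entire solution. In particular it has one if $N\le2\max_j\alpha_j$.
\item[(ii)] If it has one for the exponents $p_j$, then it has one for all exponents $0<q_j\le p_j$ with $\prod_jq_j\ne1$.
\item[(iii)] Let $N>2\max_j\alpha_j$ and $p_j^*=\frac{N+2\alpha_j}{N-2\alpha_{j+1}}$. There is a nontrivial solution if $p_j\le p_j^*$ for all $j$, with at least one strict inequality. There is none if $p_j\ge p_j^*$ for all $j$.
\end{enumerate}
\end{theorem}

\noindent In \cite{CS} uniqueness is obtained for $\alpha_j\in\{1,2,3,4\}$, $p_j\ge1$ and $N>2\max_j\alpha_j$. Existence is obtained there under a condition of Serrin type, which rules out positive solutions in $\R^N$; that statement is therefore contained in (i).

Other boundary conditions can be reduced to Theorem \ref{thm2}. Suppose that each $\alpha_j$ is a sum $\beta_{j,1}+\dots+\beta_{j,n_j}$ of positive integers, and require that on $\partial B$
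\begin{equation}\label{bc}
\frac{\partial^k}{\partial\nu^k}\Delta^{\beta_{j,1}+\dots+\beta_{j,i-1}}u_j=0,\qquad 0\le k<\beta_{j,i},\quad 1\le i\le n_j .
\end{equation}
This covers Navier's conditions and the natural conditions introduced in \cite{CS}.

\begin{corollary}\label{cor}
Let $p_j>0$ and $\prod_jp_j\ne1$. Under the conditions \eqref{bc}, system \eqref{sys} has at most one nontrivial solution. It has one if and only if it has one under Dirichlet conditions.
\end{corollary}

For $\alpha\ge1$ we compare the logarithmic derivatives of two solutions and slide one against the other by dilations, in the spirit of \cite{BN}. The comparison rests on total positivity of order two \cite{Ka}, a property recently used for radial $Q$-curvature equations in \cite{LLWY}. It is not available for $\alpha<1$. In that range we expand the factor $z^{\alpha-1}$ of Boggio's formula in Legendre polynomials. This writes the Green function as a positive combination of resolvents of a second order operator, and gives a version, adapted to the ball, of the monotonicity argument of Frank, Lenzmann and Silvestre \cite{FLS} (see also \cite{CaSi}). We conclude by continuation in $p$, as in \cite{Lin,FW2}.

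\section{The Dirichlet problem for a single equation: proof of Theorem \ref{thm1}}

\noindent We begin with three lemmas valid for all orders. The letters $c,C$ denote positive constants.

\begin{lemma}\label{lem:kernel}
Let $\gamma=\min\{\alpha,1\}$, $0<\beta\le N$ and $\beta<2\alpha$. Then
\begin{gather}
G_\alpha(x,y)\le C\theta^{\alpha-\beta/2}|x-y|^{\beta-N},\label{k1}\\
c\,\theta^\alpha\le G_\alpha(x,y)\le C\delta(x)^\alpha|x-y|^{\gamma-N}.\label{k2}
\end{gather}
The operator $f\mapsto\delta^{-\alpha}\G_\alpha f$ is compact from $L^\infty(B)$ to $C(\overline B)$.
\end{lemma}

\begin{proof}
Put $d=|x-y|$. Estimate \eqref{k1} follows from $(z+d^2)^{-N/2}\le z^{-\beta/2}d^{\beta-N}$, and the lower bound from $z+d^2\le5$. Note that $\delta(y)\le\delta(x)+2d$. If $d\ge\delta(x)$, then $G_\alpha\le C\theta^\alpha d^{-N}\le C\delta(x)^\alpha d^{\alpha-N}$. If $d<\delta(x)$, then $\theta\le3\delta(x)^2$ and we apply \eqref{k1} with $\beta=\gamma$. This proves \eqref{k2}. The kernel $\delta(x)^{-\alpha}G_\alpha$ extends continuously to $\overline B\times\overline B$ off the diagonal and is weakly singular, whence the compactness.
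\end{proof}

It is convenient to allow coefficients $\lambda_j>0$ and to consider
\begin{equation}\label{sysl}
u_j=\lambda_j\G_{\alpha_j}(|u_{j+1}|^{p_j}),\qquad j=1,\dots,m.
\end{equation}
By Lemma \ref{lem:kernel}, a nontrivial solution satisfies $c\delta^{\alpha_j}\le u_j\le C\delta^{\alpha_j}$ for all $j$. If $\prod_jp_j\neq1$, the coefficients can be removed by multiplying each $u_j$ by a constant $c_j>0$. Indeed, the linear system $\log c_j-p_j\log c_{j+1}=-\log\lambda_j$ has determinant $1-\prod_jp_j$.

The next lemma adapts the moving plane argument of Berchio, Gazzola and Weth \cite{BGW} to real orders and arbitrary positive exponents.

\begin{lemma}\label{lem:sym}
Let $\alpha_j,p_j>0$. The components of a nontrivial solution of \eqref{sysl} are radial and radially nonincreasing.
\end{lemma}

\begin{proof}
Fix a unit vector $e$. For $0<s<1$ let $\Sigma=\{x\in B:x\cdot e>s\}$, and let $\bar x$ be the reflection of $x$ in the plane $\{x\cdot e=s\}$. Then $\delta(\bar x)>\delta(x)$ on $\Sigma$. For distinct $x,y\in\Sigma$ and $G=G_\alpha$ we claim that
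\[
K(x,y):=G(\bar x,\bar y)-G(x,\bar y)>0,\qquad K(x,y)\ge G(x,y)-G(\bar x,y).
\]
We have $|x-y|=|\bar x-\bar y|<|x-\bar y|=|\bar x-y|$, and both $\theta(x,\bar y)$ and $\theta(\bar x,y)$ lie between $\theta(x,y)$ and $\theta(\bar x,\bar y)$. The first inequality is then clear from \eqref{boggio}. For the second, $G(\bar x,\bar y)-G(x,y)$ is an integral over $(\theta(x,y),\theta(\bar x,\bar y))$, while $|G(x,\bar y)-G(\bar x,y)|$ is the integral of a smaller function over a subinterval. Also $G(\bar x,y)>G(x,y)$ when $y\cdot e\le s$. Splitting $B$ into $\Sigma$, its reflection and the remainder, we get for bounded $f>0$
\begin{equation}\label{refl}
\G_\alpha f(x)-\G_\alpha f(\bar x)<\int_\Sigma K(x,y)\big(f(y)-f(\bar y)\big)\,dy,\qquad x\in\Sigma.
\end{equation}

Let $E_s$ be the set of $x\in\Sigma$ with $u_j(x)>u_j(\bar x)$ for some $j$, and let
\[
M=\max_j\sup_{x\in\Sigma}\big(u_j(x)/u_j(\bar x)-1\big)_+ .
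\]
Since $u_j$ is comparable to $\delta^{\alpha_j}$, $M$ is bounded independently of $s$. Hence $f=u_{j+1}^{p_j}$ satisfies $f(y)-f(\bar y)\le CM\mathbf 1_{E_s}(y)$. By \eqref{refl} and \eqref{k2}, with $\gamma=\min\{1,\alpha_1,\dots,\alpha_m\}$,
\[
u_j(x)-u_j(\bar x)\le CM\int_{E_s}G_{\alpha_j}(\bar x,\bar y)\,dy\le CM|E_s|^{\gamma/N}u_j(\bar x).
\]
Thus $M\le CM|E_s|^{\gamma/N}$, and $E_s$ is empty as soon as its measure is below a fixed threshold. This is the case for $s$ near $1$.

If $E_{s_0}=\emptyset$, then \eqref{refl} gives $u_j(x)<u_j(\bar x)$ in the corresponding cap for all $j$, so $|E_s|\to0$ as $s\to s_0$. The set of $s\in(0,1)$ with $E_s=\emptyset$ is therefore nonempty and open, and it is closed by continuity. So it is all of $(0,1)$. As $e$ is arbitrary, the lemma follows.
\end{proof}

From now on a radial function is regarded as a function of $t=|x|^2$, and a prime denotes $d/dt$. For $0<T\le\infty$ define
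\begin{equation}\label{rad}
\begin{aligned}
\G^T_\alpha f(t)&=\int_t^T(\tau-t)^{\alpha-1}A_\alpha f(\tau)\,d\tau,\\
A_\alpha f(\tau)&=\frac{1}{4^\alpha\Gamma(\alpha)^2}\int_0^1(1-\sigma)^{\alpha-1}\sigma^{N/2-1}f(\sigma\tau)\,d\sigma .
\end{aligned}
\end{equation}
Note the scaling law $(\G_\alpha^Tf)(\mu t)=\mu^\alpha\G_\alpha^{T/\mu}[f(\mu\,\cdot)](t)$. Factorizations into two Abel integrals of this kind are classical in potential theory.

\begin{lemma}\label{lem:rad}
On nonnegative radial functions $\G_\alpha=\G^1_\alpha$, and the two definitions of $\G_\alpha^\infty$ agree.
\end{lemma}

\begin{proof}
Let $t=|x|^2$ and $\eta=|y|^2$. In \eqref{boggio} substitute $z=(\tau-t)(\tau-\eta)/\tau$, where $\max\{t,\eta\}<\tau<T$ and $T=1$ or $\infty$. Then
\[
dz=\Big(1-\frac{t\eta}{\tau^2}\Big)d\tau,\qquad z+|x-y|^2=\tau\Big(1-\frac{2x\cdot y}\tau+\frac{t\eta}{\tau^2}\Big).
\]
Since the Poisson kernel has mean one, the mean of $(z+|x-y|^2)^{-N/2}$ over the sphere $|y|^2=\eta$ is $\tau^{-N/2}(1-t\eta/\tau^2)^{-1}$. The mean of the Green function is therefore
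\[
k_\alpha\int_{\max\{t,\eta\}}^T(\tau-t)^{\alpha-1}(\tau-\eta)^{\alpha-1}\tau^{1-\alpha-N/2}\,d\tau .
\]
Integrate against $\pi^{N/2}\Gamma(N/2)^{-1}\eta^{N/2-1}f(\eta)\,d\eta$ and put $\eta=\sigma\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1} in the case $\alpha\ge1$}

For a positive function $u$ write $\ell_u=-u'/u$. The key fact is that the Green operator preserves the order of these logarithmic derivatives.

\begin{lemma}\label{lem:comp}
Let $\alpha\ge1$ and $0<S\le T\le\infty$. Let $f$ and $g$ be positive, bounded and continuous on $[0,S)$ and $[0,T)$ respectively, and suppose that $u=\G_\alpha^Sf$ and $v=\G_\alpha^Tg$ are finite at $0$.
\begin{enumerate}
\item[(a)] $\ell_u$ is positive and continuous on $[0,S)$. If $S<\infty$, then $\ell_u(t)\to\infty$ as $t\to S$.
\item[(b)] If $f/g$ is nonincreasing on $[0,S)$, then $\ell_u\ge\ell_v$ on $[0,S)$. The inequality is strict at every point if $S<T$.
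\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=A_\alpha$. We have $-u'=Af$ if $\alpha=1$, and
\[
-u'(t)=(\alpha-1)\int_t^S(\tau-t)^{\alpha-2}Af(\tau)\,d\tau\qquad\text{if }\alpha>1 .
\]
The function $Af$ is positive, bounded and continuous, and it is bounded away from zero if $S<\infty$. This gives (a).

For (b) we use Chebyshev's inequality: two nonincreasing functions have nonnegative covariance with respect to any probability measure. Let $0<\tau_1<\tau_2<S$. Apply the inequality on $(0,\tau_2)$, with the measure proportional to $(\tau_2-\eta)^{\alpha-1}\eta^{N/2-1}g(\eta)\,d\eta$, to the functions
\[
\frac{f(\eta)}{g(\eta)}\qquad\text{and}\qquad\Big(\frac{\tau_1-\eta}{\tau_2-\eta}\Big)^{\alpha-1}\mathbf 1_{\{\eta<\tau_1\}}.
\]
The second one is nonincreasing because $\alpha\ge1$. The result is that $h=Af/Ag$ satisfies $h(\tau_1)\ge h(\tau_2)$. Extend $h$ by zero to $[S,T)$; it remains nonincreasing.

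Fix $t<S$, and let $\mathbb E$ be the mean on $(t,T)$ with respect to the probability measure $v(t)^{-1}(\tau-t)^{\alpha-1}Ag(\tau)\,d\tau$. If $\alpha=1$, then $\ell_u(t)=\ell_v(t)\,h(t)/\mathbb E h$. If $\alpha>1$, then with $\omega(\tau)=(\alpha-1)/(\tau-t)$,
\[
\ell_v(t)=\mathbb E\omega,\qquad \ell_u(t)=\mathbb E(\omega h)/\mathbb Eh .
\]
In both cases $\ell_u(t)\ge\ell_v(t)$. If $S<T$, then $h$ is positive on $(t,S)$ and zero on $(S,T)$. As $\omega$ is strictly decreasing, the inequality is then strict in both cases.
\end{proof}

We carry out the sliding directly for systems, since this costs nothing.

\begin{proposition}\label{prop}
Let $\alpha_j\ge1$, $0<q_j\le p_j$ and $T\in\{1,\infty\}$. Let $(u_j)$ be a nontrivial solution of \eqref{sysl}. Let $v_j$ be positive, bounded and continuous on $[0,T)$, and suppose that each $v_j$ is a positive multiple of $\G^T_{\alpha_j}(v_{j+1}^{q_j})$. Then $T=1$, and $\ell_{u_j}\ge\ell_{v_j}$ on $[0,1)$ for all $j$.
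\end{proposition}

\begin{proof}
By Lemmas \ref{lem:sym}, \ref{lem:rad} and \ref{lem:comp}(a), $1/\ell_{u_j}$ extends continuously to $[0,1]$, with value $0$ at $t=1$. Hence
\[
Q(\mu)=\max_j\max_{0\le t\le1}\frac{\ell_{v_j}(t/\mu)}{\mu\,\ell_{u_j}(t)}
\]
is continuous for $\mu>1/T$, and $Q(\mu)\to0$ as $\mu\to\infty$.

Suppose that $Q(\mu)\le1$. This says that $u_j(\mu t)/v_j(t)$ is nonincreasing on $[0,1/\mu)$ for every $j$. The same is then true of
\[
\frac{u_{j+1}(\mu t)^{p_j}}{v_{j+1}(t)^{q_j}}=\Big(\frac{u_{j+1}(\mu t)}{v_{j+1}(t)}\Big)^{q_j}u_{j+1}(\mu t)^{p_j-q_j}.
\]
By the scaling law, $u_j(\mu\,\cdot)$ is a multiple of $\G^{1/\mu}_{\alpha_j}[u_{j+1}(\mu\,\cdot)^{p_j}]$. Lemma \ref{lem:comp}(b) with $S=1/\mu<T$ gives $\mu\,\ell_{u_j}(t)>\ell_{v_j}(t/\mu)$ for all $t\in[0,1)$ and all $j$. Thus $Q(\mu)<1$.

So $Q$ never takes the value $1$, and $Q(\mu)<1$ for all $\mu>1/T$. If $T=\infty$ this is absurd, because $Q(\mu)\ge\ell_{v_1}(0)/(\mu\ell_{u_1}(0))\to\infty$ as $\mu\to0$. If $T=1$, let $\mu\to1$.
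\end{proof}

Let $u,v$ be nontrivial solutions of \eqref{eq}. Applying Proposition \ref{prop} in both directions we find $\ell_u=\ell_v$, that is, $u=cv$. The equation gives $c=c^p$, so $u=v$. The range of existence is the case $m=1$ of Theorem \ref{thm2}(i) and (iii), proved in Section \ref{sec:sys}. \qed

\subsection{Proof of Theorem \ref{thm1} in the case $0<\alpha<1$}

Here we write $\G=\G_\alpha$ and $A=A_\alpha$, and a subscript $r$ denotes the derivative with respect to $r=|x|$. Since $1-\sigma\tau\ge1-\tau$, formula \eqref{rad} gives $A(\delta^{\alpha-1})\le C\delta^{\alpha-1}$, and so
\begin{equation}\label{sing}
\G(\delta^{\alpha-1})\le C\delta^{2\alpha-1}.
\end{equation}
The following inequality takes the place of Lemma \ref{lem:comp}.

\begin{lemma}\label{lem:energy}
Let $g\in C^1(B)$ be radial with $|g|+\delta|\nabla g|\le C\delta^{2\alpha}$, and let $W=\delta^{1-\alpha}\G(\delta^{-1-\alpha}g)$. Then
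\begin{equation}\label{energy}
g(0)W(0)+\int_0^1g_rW\,dr\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{sing}, $W$ is bounded. Replacing $g$ by $g\,\chi(\delta/\varepsilon)$, where $\chi$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$, and using dominated convergence, we may assume that $g$ has compact support in $B$. Put $h=\delta^{-2}g$, $D=z\theta+|x-y|^2$ and $E=\theta D^{-N/2}$. For a function $\varphi$ on $(0,1)$ define
\[
K_\varphi(x,y)=k_1\int_0^1\varphi(z)E\,dz,\qquad W_\varphi=\int_BK_\varphi(\cdot,y)h(y)\,dy .
\]
By \eqref{boggio}, $K_1=G_1$ and $K_{z^{\alpha-1}}=(k_1/k_\alpha)\theta^{1-\alpha}G_\alpha$. Hence $W$ is a positive multiple of $W_{z^{\alpha-1}}$.

\medskip\noindent\emph{Step 1. Legendre polynomials give resolvents.} With $b=1-z\delta(y)$ one has
\begin{gather*}
\Delta_xD=2Nb,\qquad|\nabla_xD|^2=4bD-4z(1-z)\delta(y)^2,\\
x\cdot\nabla_xD=D-b\,\delta(x)+(1-2z)\delta(y).
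\end{gather*}
Writing $a=N/2$, it follows that
\begin{align*}
\tfrac14\delta(x)^2\Delta_xE&=a(1-2z)\theta^2D^{-a-1}-a(a+1)z(1-z)\theta^3D^{-a-2}\\
&=-\partial_z\big(z(1-z)\partial_zE\big).
\end{align*}
Let $\varphi(z)=P_n(1-2z)$, where $P_n$ is the Legendre polynomial of degree $n\geq0$. Then $\varphi(0)=1$, $|\varphi|\le1$ and $-(z(1-z)\varphi_z)_z=n(n+1)\varphi$. Let $K^\varepsilon$ be defined as $K_\varphi$, with the integral taken over $(\varepsilon,1)$. Two integrations by parts give
\[
\tfrac14\delta(x)^2\Delta_xK^\varepsilon=n(n+1)K^\varepsilon+k_1\varepsilon(1-\varepsilon)\big(\varphi\,\partial_zE-\varphi_zE\big)\big|_{z=\varepsilon}.
\]
Let $\varepsilon\to0$, with $x,y$ in compact subsets of $B$. Then $\varepsilon E|_{z=\varepsilon}\to0$ in $L^1(dy)$, while
\[
-k_1\varepsilon\,\partial_zE|_{z=\varepsilon}=ak_1\varepsilon\theta^2(\varepsilon\theta+|x-y|^2)^{-a-1}
\]
is an approximate identity of limiting mass $\delta(x)^2/4$. Therefore $w=W_\varphi$ solves
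\begin{equation}\label{res}
-\delta^2\Delta w+4n(n+1)w=g\quad\text{in }B
\end{equation}
in the sense of distributions, and hence classically. Moreover $w$ is radial, and $|w|\le\G_1|h|$, so that $w$ vanishes on $\partial B$.

\medskip\noindent\emph{Step 2. The inequality for a resolvent.} Let $R<1$ be such that $g=0$ for $r\geq R$. Multiply \eqref{res} by $-w_r$ and integrate in $r$ over $(0,R)$:
\begin{multline*}
g(0)w(0)+\int_0^1g_rw\,dr=\tfrac12(\delta w_r)^2\big|_{r=R}+\int_0^R\Big(2r\delta+\frac{N-1}r\delta^2\Big)w_r^2\,dr\\
+2n(n+1)\big(w(0)^2-w^2|_{r=R}\big).
\end{multline*}
Letting $R\to1$, we see that $w$ satisfies \eqref{energy}.

\medskip\noindent\emph{Step 3. Superposition.} The left side of \eqref{energy}, evaluated at $W_\varphi$, is linear in $\varphi$. Put $\xi=1-2z$. By the recurrence $(2n+1)\xi P_n=(n+1)P_{n+1}+nP_{n-1}$, each power $(1-z)^k=2^{-k}(1+\xi)^k$ is a combination of the $P_n(\xi)$ with nonnegative coefficients. So \eqref{energy} holds for $W_{(1-z)^k}$. Finally
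\[
z^{\alpha-1}=\sum_{k\ge0}\frac{(1-\alpha)(2-\alpha)\cdots(k-\alpha)}{k!}(1-z)^k,
\]
and all the coefficients are positive because $\alpha<1$. Dominated convergence gives \eqref{energy} for $W_{z^{\alpha-1}}$.
\end{proof}

\begin{remark}
Up to a conformal change, \eqref{res} is a resolvent equation for the Laplacian of hyperbolic space. For the connection between Boggio's formula and hyperbolic Green functions, see \cite{LY}.
\end{remark}

In the next two lemmas $p\ge1$, $\lambda>0$, and $u$ is a nontrivial solution of $u=\lambda\G(|u|^p)$. We set
\[
q=\lambda pu^{p-1},\qquad\zeta=tu'=\tfrac12x\cdot\nabla u,\qquad J=\int_B\delta^{\alpha-1}u^p\,dx .
\]
By Lemma \ref{lem:sym}, $q$ is positive, radial and nonincreasing.

We need the interior estimates of \cite[Corollaries 2.4 and 2.5]{RS1}, which extend from smooth to distributional solutions by mollification. If $(-\Delta)^\alpha w=h$ in $B_2$ and $I=\int_{\R^N}|w|(1+|y|)^{-N-2\alpha}dy$, then
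\begin{align*}
\|w\|_{C^\beta(B_{1/2})}&\le C\big(I+\|w\|_{L^\infty(B_2)}+\|h\|_{L^\infty(B_2)}\big)&&\text{if }0<\beta<2\alpha,\\
\|w\|_{C^{\beta+2\alpha}(B_{1/2})}&\le C\big(I+\|w\|_{C^\beta(B_2)}+\|h\|_{C^\beta(B_2)}\big)&&\text{if }\beta>0,\ \beta,\beta+2\alpha\notin\mathbb N .
\end{align*}
For $x_0\in B$ and $\rho=(1-|x_0|)/4$, apply them to $w(y)=\rho^{-\alpha}u(x_0+\rho y)$, with $u=0$ outside $B$. This function is at most $C(1+|y|)^\alpha$, is comparable to $1$ in $B_2$, and solves $(-\Delta)^\alpha w=\lambda\rho^{\alpha+\alpha p}w^p$ there. Iterating, we obtain $u\in C^\infty(B)$ and
\begin{equation}\label{reg}
|\nabla^ku|\le C_k\delta^{\alpha-k},\qquad|\nabla^kq|\le C_k\delta^{-k}\qquad(k\ge0).
\end{equation}

\begin{lemma}\label{lem:poh}
With $\kappa=\lambda k_\alpha J>0$ we have
\begin{gather}
\zeta=\G(q\zeta)+\alpha u-\kappa\delta^{\alpha-1},\label{zeta}\\
\lambda k_\alpha J^2=\Big(\alpha-\frac{N(p-1)}{2(p+1)}\Big)\int_Bu^{p+1}dx .\label{poh}
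\end{gather}
\end{lemma}

\begin{proof}
For $f\in C^1([0,1])$, differentiating $\G f(t)=t^\alpha\int_1^{1/t}(\sigma-1)^{\alpha-1}Af(\sigma t)\,d\sigma$ gives
\[
t(\G f)'=\alpha\G f+\G(tf')-Af(1)\,\delta^{\alpha-1}.
\]
This remains true for $f=\lambda u^p$. Indeed, $|f'|\le C\delta^{\alpha-1}$ by \eqref{reg}, so we may apply the identity to $f(\mu\,\cdot)$ and let $\mu\uparrow1$, using \eqref{sing}. Since $tf'=q\zeta$ and $Af(1)=\lambda k_\alpha J$, we get \eqref{zeta}.

Now integrate \eqref{zeta} against $u^p$. By the symmetry of $G_\alpha$ and an integration by parts,
\[
\int_Bu^p\,\G(q\zeta)=p\int_Bu^p\zeta,\qquad\int_Bu^p\zeta=-\frac N{2(p+1)}\int_Bu^{p+1}.
\]
This gives \eqref{poh}, which is the Pohozaev identity of \cite{RS2} in the radial case.
\end{proof}

\begin{lemma}\label{lem:inj}
Let $\phi\in C(\overline B)$ be radial and let $\varrho\in\R$. If $\phi=\G(q\phi)+\varrho u$ and $\phi(0)=0$, then $\varrho=0$ and $\phi\equiv0$.
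\end{lemma}

\begin{proof}
By Lemma \ref{lem:kernel}, $|\phi|\le C\delta^\alpha$, and the argument that led to \eqref{reg} gives $\phi\in C^\infty(B)$ and $|\nabla\phi|\le C\delta^{\alpha-1}$. By \eqref{zeta}, the function $\psi=\phi-(\varrho/\alpha)\zeta$ satisfies
\begin{equation}\label{psi}
\psi=\G(q\psi)+\frac{\varrho\kappa}\alpha\,\delta^{\alpha-1},\qquad\psi(0)=0 .
\end{equation}
Put $V=\delta^{1-\alpha}\psi$, $b=\delta^{2\alpha}q$ and $g=bV$. By \eqref{reg}, $|V|+\delta|\nabla V|\le C$, so $g$ is admissible in Lemma \ref{lem:energy}. Since $\delta^{-1-\alpha}g=q\psi$, the corresponding function is $W=V-\varrho\kappa/\alpha$. Now $V$ vanishes at the origin and $b$ vanishes on $\partial B$, so $\int_0^1g_r\,dr=0$, and \eqref{energy} reads
\[
0\le\int_0^1(bV)_rV\,dr=\frac12\int_0^1b_rV^2\,dr .
\]
But $b_r<0$ for $0<r<1$. Hence $\psi\equiv0$. Then \eqref{psi} gives $\varrho=0$, and $\phi\equiv0$.
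\end{proof}

We can now finish the proof. By \eqref{poh} there is no nontrivial solution unless $(N-2\alpha)p<N+2\alpha$. Fix $p_0>1$ in this range. Let $\mathcal S$ be the set of triples $(p,\lambda,w)$, with $1\le p\le p_0$, $\lambda>0$ and $w\in C(\overline B)$ radial and positive on $\overline B$, such that $u=\delta^\alpha w$ satisfies
\begin{equation}\label{norm}
u=\lambda\G(u^p),\qquad u(0)=1 .
\end{equation}
For $p>1$, the map $u\mapsto\lambda^{1/(p-1)}u$ identifies the fibre of $\mathcal S$ over $p$ with the set of nontrivial solutions of \eqref{eq}.

\medskip\noindent\emph{The set $\mathcal S$ is compact.} The constants below are uniform on $\mathcal S$. Since $0\le u\le1$, we have $\lambda\ge c$. Let $X=\|u\|_{L^{p+1}}$. As $u$ is nonincreasing, $J\le C\int_{B_{1/2}}u^p$. So \eqref{k2} gives $u\ge c\lambda J\delta^\alpha$, whence $\lambda J\le CX$. By \eqref{poh}, $X^{p+1}\le C\lambda J^2\le CX^2/\lambda$, that is,
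\begin{equation}\label{apriori}
\lambda X^{p-1}\le C .
\end{equation}
Choose $s$ with $\max\{1,\frac N{2\alpha}\}<s<\frac{p_0+1}{p_0-1}$. By \eqref{k1} with $N/s<\beta<\min\{N,2\alpha\}$, the function $G_\alpha(0,\cdot)$ belongs to $L^{s/(s-1)}$. Using H\"older's inequality, $u\le1$ and \eqref{apriori},
\[
1=u(0)\le C\lambda\|u^p\|_{L^s}\le C\lambda X^{\min\{p,(p+1)/s\}}\le CX^{\epsilon},
\]
where $\epsilon=\min\{1,\frac{p+1}s-(p-1)\}$ is bounded away from zero for $1\le p\le p_0$. Hence $X\ge c$, and $\lambda\le C$ by \eqref{apriori}. By Lemma \ref{lem:kernel}, the functions $w=\lambda\delta^{-\alpha}\G(u^p)$ form a precompact set, and their limits are positive on $\overline B$. This proves the claim.

\medskip\noindent\emph{The set $\mathcal S$ is locally a graph over $p$.} Problem \eqref{norm} says that
\[
F(p,\lambda,w)=\big(w-\lambda\delta^{-\alpha}\G(\delta^{\alpha p}w^p),\ w(0)-1\big)
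\]
vanishes. The map $F$ is of class $C^1$ for $p>0$ and $w$ in the open set of positive radial functions in $C(\overline B)$. By Lemma \ref{lem:kernel}, its derivative with respect to $(\lambda,w)$ is Fredholm of index zero. If $(\dot\lambda,\dot w)$ lies in the kernel at a point of $\mathcal S$, then $\phi=\delta^\alpha\dot w$ satisfies $\phi=\G(q\phi)+(\dot\lambda/\lambda)u$ and $\phi(0)=0$. By Lemma \ref{lem:inj} the kernel is trivial, and the implicit function theorem applies.

\medskip
These two facts show that the number of points of $\mathcal S$ over $p$ is finite and independent of $p\in[1,p_0]$. For $p=1$ this number is one, by the Krein--Rutman theorem for the compact and strongly positive operator $w\mapsto\delta^{-\alpha}\G(\delta^\alpha w)$. So \eqref{eq} has exactly one nontrivial solution for $p=p_0$. \qed

\begin{remark}
For $0<\alpha<1$ and $p>1$ the solution is nondegenerate among radial functions. Indeed, if $\phi=\G(q\phi)$ is radial, then Lemma \ref{lem:inj} applies to $\phi-\phi(0)u/u(0)$ with $\varrho=(p-1)\phi(0)/u(0)$, and gives $\phi\equiv0$.
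\end{remark}

\section{Proof of Theorem \ref{thm2}}\label{sec:sys}

\subsection{Existence}

We write $\G^T_j=\G^T_{\alpha_j}$ and $A_j=A_{\alpha_j}$. The case $T=\infty$ of Proposition \ref{prop} says the following.
\begin{quote}
$(*)$ If \eqref{sys} has a nontrivial solution, then there is no entire solution for any exponents $0<q_j\le p_j$.
\end{quote}
Thus (i) and (ii) follow once we show that either \eqref{sys} has a nontrivial solution or \eqref{entire} has an entire solution. As in \cite{Sc,CS}, we do this by blowing up an auxiliary problem.

\medskip\noindent\emph{Step 1. An auxiliary system.} Let $0<\varepsilon<1$ and $\mathcal K=\{v\in C([0,1]):0\le v\le1\}$. Since $\alpha_j\ge1$, the function $\G_j^1(v^{p_j}+\varepsilon)$ is nonincreasing. Dividing it by its value at $0$ defines a continuous compact map of $\mathcal K$ into itself. Schauder's theorem, applied to the composition of these $m$ maps, yields $v_j\in\mathcal K$ and $\lambda_j\ge c$ with
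\[
v_j=\lambda_j\G^1_j(v_{j+1}^{p_j}+\varepsilon),\qquad v_j(0)=1 .
\]
If all the $\lambda_j$ remain bounded along a sequence $\varepsilon\to0$, then Lemma \ref{lem:kernel} gives in the limit a nontrivial solution of \eqref{sysl}, and hence of \eqref{sys}.

\medskip\noindent\emph{Step 2. Blow-up.} Otherwise $T=\max_j\lambda_j^{1/\alpha_j}\to\infty$ as $\varepsilon\to0$. Put $V_j(t)=v_j(t/T)$ and $\nu_j=\lambda_jT^{-\alpha_j}$, so that $\max_j\nu_j=1$. Then
\[
V_j(t)=\int_t^T(\tau-t)^{\alpha_j-1}w_j(\tau)\,d\tau,\qquad w_j=\nu_jA_j(V_{j+1}^{p_j}+\varepsilon)\le C .
\]
Splitting the integral for $V_j'$ at $\tau=t+1$ gives $|V_j'|\le\sup w_j+(\alpha_j-1)V_j(0)\le C$. Along a subsequence, $\nu_j\to\bar\nu_j$ and $V_j\to U_j$ locally uniformly, with $0\le U_j\le U_j(0)=1$. Also $w_j\to\bar w_j=\bar\nu_jA_j(U_{j+1}^{p_j})$ locally uniformly.

For $t<R<T$, the contribution of $\tau>R$ to $V_j(t)$ lies between $(1-t/R)^{\alpha_j-1}$ and $1$ times the quantity $1-\int_0^R\tau^{\alpha_j-1}w_j\,d\tau$. Letting first $\varepsilon\to0$ and then $R\to\infty$, we find
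\[
U_j(t)=\int_t^\infty(\tau-t)^{\alpha_j-1}\bar w_j\,d\tau+d_j,\qquad d_j=1-\int_0^\infty\tau^{\alpha_j-1}\bar w_j\,d\tau\ge0 .
\]
Suppose that $\bar\nu_j>0$. Since $U_{j+1}\ge d_{j+1}$ and the last integral is finite, $d_{j+1}=0$. This forces $\bar\nu_{j+1}>0$. As $\max_j\bar\nu_j=1$, going round the cycle gives $\bar\nu_j>0$ and $d_j=0$ for all $j$. Thus $U_j=\bar\nu_j\G_j^\infty(U_{j+1}^{p_j})>0$, and removing the coefficients yields an entire solution. This proves (i) and (ii).

\medskip\noindent\emph{Step 3. The exponents $p_j^*$.} Let $a_j=N/2-\alpha_j>0$ and $b_j=N/2+\alpha_j=p_j^*a_{j+1}$. The two integrals in \eqref{rad} are Beta integrals when $f=(t+\rho)^{-b_j}$, and they give
\begin{equation}\label{bubble}
\G_j^\infty\big[(t+\rho)^{-b_j}\big]=C_j\rho^{-\alpha_j}(t+\rho)^{-a_j},\qquad\rho>0 .
\end{equation}
So suitable multiples of the functions $(1+t)^{-a_j}$ form an entire solution for the exponents $p_j^*$. The nonexistence statement in (iii) now follows from $(*)$.

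For the existence statement, let $(U_j)$ be an entire solution with $p_j\le p_j^*$ for all $j$. By (i), it suffices to show that $p_j=p_j^*$ for all $j$. For $f\ge0$ the function $\tau^{N/2}A_jf(\tau)$ is a multiple of $\int_0^\tau(1-\eta/\tau)^{\alpha_j-1}\eta^{N/2-1}f(\eta)\,d\eta$, so it is nondecreasing. Hence so is
\[
t^{a_j}U_j(t)=\int_1^\infty(\sigma-1)^{\alpha_j-1}\,t^{N/2}A_j(U_{j+1}^{p_j})(\sigma t)\,d\sigma .
\]
In other words $t\,\ell_{U_j}\le a_j$. In particular all the $\ell_{U_j}$ are bounded by some constant $L$, and
\[
\rho_j=\inf_{t\ge0}\Big(\frac{a_j}{\ell_{U_j}(t)}-t\Big)\in[0,\infty).
\]
The function $g=U_{j+1}^{p_j}$ satisfies
\[
\frac{b_j}{\ell_g(t)}-t=\frac{p_j^*}{p_j}\,\frac{a_{j+1}}{\ell_{U_{j+1}}(t)}-t\ \ge\ \rho:=\rho_{j+1}+\Big(\frac{p_j^*}{p_j}-1\Big)\frac{a_{j+1}}L .
\]
If $\rho>0$, this says that $(t+\rho)^{-b_j}/g$ is nonincreasing. Lemma \ref{lem:comp}(b) with $S=T=\infty$ and \eqref{bubble} then give $\ell_{U_j}\le a_j/(t+\rho)$, that is, $\rho_j\ge\rho$. The same inequality is trivial if $\rho=0$. Summing it over $j$, we obtain $\sum_j(p_j^*/p_j-1)a_{j+1}\le0$. Hence $p_j=p_j^*$ for all $j$, and (iii) is proved.

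\subsection{Uniqueness}

Let $(u_j)$ and $(v_j)$ be nontrivial solutions of \eqref{sys}. Both are positive and radial by Lemmas \ref{lem:kernel} and \ref{lem:sym}. Proposition \ref{prop}, applied in both directions with $q_j=p_j$, gives $\ell_{u_j}=\ell_{v_j}$. So $u_j=c_jv_j$ with constants $c_j>0$, and the equations give $c_j=c_{j+1}^{p_j}$. Since $\prod_jp_j\ne1$, all the $c_j$ equal $1$. This completes the proof of Theorem \ref{thm2}. \qed

\subsection{Other boundary conditions: proof of Corollary \ref{cor}}

Under \eqref{bc} the system reads
\[
u_j=\G_{\beta_{j,1}}\cdots\G_{\beta_{j,n_j}}(|u_{j+1}|^{p_j}).
\]
The intermediate functions in this composition are nonnegative. Taking them as new unknowns, we obtain a system of the form \eqref{sys} with Dirichlet conditions, orders $\beta_{j,i}$, and additional exponents equal to $1$. Theorem \ref{thm2} gives uniqueness.

By Theorem \ref{thm2}(i), it remains to check that the enlarged system has an entire solution exactly when \eqref{entire} has one. This follows from the composition rule $\G^\infty_\beta\G^\infty_{\beta'}=\G^\infty_{\beta+\beta'}$ on positive functions, both sides being infinite if $2(\beta+\beta')\ge N$. The intermediate potentials are bounded, because $\G_\beta^\infty f\le C(\sup f+\G_\alpha^\infty f)$ for $f\geq0$ and $\beta\le\alpha<N/2$. \qed

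\subsection*{Open problems}
We have not proved uniqueness for systems with $m\ge2$ in which some $\alpha_j<1$. The proof of Lemma \ref{lem:comp} needs $\alpha\ge1$, and that of Lemma \ref{lem:inj} uses that there is a single equation. Moreover, Theorem \ref{thm2} shows that the exponents for which \eqref{sys} is solvable form a monotone region with $(p_1^*,\dots,p_m^*)$ on its boundary, but we do not have an explicit equation for this boundary in the non-variational case.

\end{document}
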